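\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\proj{\mathbb{P}}
\def\Mod{\mathrm{Mod}}
\def\Br{\mathrm{Br}}
\def\Sp{\mathrm{Sp}}
\def\GL{\mathrm{GL}}
\def\sgn{\mathrm{sgn}\,}
\def\mB{{\mathcal B}}
\def\mD{{\mathcal D}}
\def\mF{{\mathcal F}}
\def\mK{{\mathcal K}}
\def\mM{{\mathcal M}}
\def\mN{{\mathcal N}}
\def\mP{{\mathcal P}}
\def\mU{{\mathcal U}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\eps}{\varepsilon}

\title{Chains of Curves and the Undecidability of Algebraic Simple
Connectivity in Characteristic Zero}
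\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether a smooth complex projective surface,
given by equations with integer coefficients, has a nontrivial connected finite
\'etale cover. Equivalently, the existence of a nontrivial flat connection is
undecidable. Hence the smallest degree of such a cover and the smallest rank of
such a connection have no computable bound in terms of the equations, in
contrast with the single exponential bounds for de Rham cohomology.
The main theoretical step is a construction of projective varieties on which
chains of compact curves generate iterated wreath products that are visible in
finite covers. We encode a counter machine in these groups, and transfer the
resulting relations to the fundamental group of a surface by means of
symplectic quotients of braid groups.
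\end{abstract}

\noindent{\bf Mathematics Subject Classification (2020)} 14Q20, 14F35, 20F10, 03D35

\section{Introduction}
A basic task of algorithmic algebraic geometry is to find out which topological
invariants of a variety can be computed from its equations, and at what cost.
For cohomology there are strong positive answers. Algorithms for algebraic de
Rham cohomology are given in~\cite{OT,Wal}. Scheiblechner~\cite{Sch09} computes
the de Rham cohomology of a smooth projective variety in parallel polynomial
time. His algorithm rests on a single exponential bound for the pole orders
needed to represent all classes. A similar bound for smooth affine varieties is
proved in~\cite{Sch12}.

The nonabelian counterpart of first de Rham cohomology is the set of vector
bundles with flat connection. The first question about it is whether it is
trivial. For a smooth connected complex projective variety $Y$ the following
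are equivalent, by the Riemann--Hilbert correspondence, Malcev's theorem on
linear groups, and the Riemann existence theorem:
\begin{itemize}
\item every flat connection on $Y$ is trivial;
\item $\pi_1(Y)$ has no nontrivial finite quotient;
\item $Y$ has no connected finite \'etale cover of degree greater than one.
\end{itemize}
One then calls $Y$ {\em algebraically simply connected}. Connections of a given
rank and covers of a given degree can be found algorithmically. So the
property would be decidable if there were any computable bound on the rank or
degree that has to be examined.

For arbitrary finitely presented groups, Bridson and Wilton~\cite{BW}, building
on Slobodskoi~\cite{Sl}, proved that the existence of a nontrivial finite
quotient is undecidable. This settles the question for singular varieties,
whose fundamental groups are arbitrary~\cite{Si,KK}. Fundamental groups of
smooth projective varieties are severely restricted by Hodge
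theory~\cite{ABCKT}, and adding a relation to such a group usually destroys its
geometric origin. Toledo~\cite{To} showed that they need not be residually
finite, and Hu and Wu~\cite{HW} recently constructed infinite ones without
nontrivial finite quotients. We are not aware of an earlier undecidability
result for the finite quotients of these groups.

\subsection{Main Result}
We show that algebraic simple connectivity is undecidable already for surfaces.
Curves cause no difficulty, since there the genus decides it.

\begin{theorem}\label{thm:main}
Let $I_+,I_-\subseteq\N$ be disjoint recursively enumerable sets. There is an
algorithm which, given $n$, computes equations over $\overline\Q\subset\C$ of a
smooth connected projective surface $Y_n$ with the following properties.
\begin{enumerate}
\item[(i)] If $n\in I_+$, then $Y_n$ has a connected finite \'etale cover of
degree greater than one.
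\item[(ii)] If $n\in I_-$, then $Y_n(\C)$ is simply connected.
\end{enumerate}
\end{theorem}

Choosing $I_+$ and $I_-$ recursively inseparable gives the following.

\begin{corollary}\label{cor:main}
Consider smooth connected complex surfaces $Y\subseteq\proj^k$ given by
homogeneous polynomials of degree at most $d$ with integer coefficients.
\begin{enumerate}
\item[(i)] No algorithm decides whether $Y$ is algebraically simply connected,
or equivalently whether $Y$ carries a nontrivial flat connection.
\item[(ii)] For those $Y$ that are not algebraically simply connected, no
computable function of $k$ and $d$ bounds the least degree of a nontrivial
connected \'etale cover. The same holds for the least rank of a nontrivial flat
connection.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:main} also shows that topological simple connectivity is
undecidable for surfaces over $\overline\Q$. The algebraic statement requires
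more, because the fundamental group in case~(i) has to be detected by a finite
quotient.

\subsection{Chains of Curves}
The relations that we are able to impose are loops on curves. To prescribe a
single loop without killing much else, one needs chains of curves whose
components have trivial monodromy, while a closed chain does not. We call a
group generated by such chains {\em linked}. Bogomolov and Katzarkov~\cite{BK}
proposed chains of this kind as a source of counterexamples to the Shafarevich
conjecture, and that conjecture has recently been disproved~\cite{OAI}.

The proof has three parts. In \S\ref{se:linked} we obtain one infinite
residually finite linked group by Golod's method~\cite{Go}, and then show that
linked groups are closed under a wreath product construction. In
\S\ref{se:machine} we encode a counter machine in the resulting groups. In
\S\ref{se:relations} we construct a projective group which collapses when the
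relations along a given curve are contradictory, and which inherits finite
quotients when they are not.

Several ideas come from earlier work. Letting the monodromy of a pencil act on
a quotient of the fibre group in which the vanishing cycles have finite order is
taken from~\cite{BK}. The simulation of counter machines in modules is due to
Kharlampovich~\cite{Kh}, see also~\cite{KMS}. We use the embedding of
Magnus~\cite{Mag}, the fibre product of Mihailova~\cite{Mih}, and a commutator
trick familiar from presentations of Steinberg groups~\cite{KM}. The
presentation of $\Sp_{2g}(\F_3)$ by braids is due to Assion~\cite{As}.

\section{Preliminaries}
\subsection{Basic Notations}\label{ss:basics}
Varieties are complex and connected. A {\em projective group} is the
fundamental group of a smooth projective variety. By the Lefschetz theorem and
specialization in a smooth family, it is also the fundamental group of a smooth
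projective surface over $\overline\Q$. These surfaces can be enumerated, and a
presentation of the fundamental group can be computed from a semialgebraic
triangulation~\cite{BPR}. Every finite group acts freely on some simply
connected smooth projective variety~\cite{Se}.

A {\em nodal curve} is a connected projective curve with only nodes as
singularities and with at least two components, all of them smooth. We write
$[g,h]=ghg^{-1}h^{-1}$ and $\Phi(N)=[N,N]N^2$, and denote normal closures by
$\ncl{\cdot}$.

\subsection{Loops at Infinity}
Let $U$ be a smooth quasi-projective variety with a smooth compactification
$\overline U$. Take a holomorphic map from a disc to $\overline U$ which sends
the punctured disc into $U$. The class in $\pi_1(U)$ of a small circle, or any
conjugate of it, is a {\em loop at infinity}. This notion does not depend on
$\overline U$. A loop in a finite \'etale cover of $U$ is a loop at infinity iff
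its image in $U$ is one.

\begin{lemma}\label{lem:orbifold}
Let $\rho$ be a homomorphism from $\pi_1(U)$ to any group, and assume that each
loop at infinity has image of finite order. Then the quotient $\Gamma$ of
$\pi_1(U)$ by all loops at infinity in $\ker\rho$ is a projective group.
\end{lemma}
\begin{proof}
Let the boundary of $\overline U$ have simple normal crossings. The loops at
infinity are the conjugates of the elements of the monoids $\N^k$ generated by
the meridians at the finitely many strata. Each monoid $\N^k\cap\ker\rho$ is
finitely generated. After blowing up strata, each of these finitely many
generators is a power of a single meridian. Hence
$\Gamma=\pi_1(U)/\ncl{\mu_i^{m_i}}$, where $\mu_i$ runs through the meridians of
the boundary components $D_i$, and $m_i$ is the order of $\rho(\mu_i)$.

Thus $\Gamma$ is the fundamental group of the stack obtained by extracting
$m_i$-th roots of the $D_i$. Let $M_i$ be the tautological line bundles on this
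stack, and form the projective bundle of
$({\mathcal O}\oplus\bigoplus_iM_i)^{\oplus3}$. The points with nontrivial
stabilizer have codimension at least three in it. Their complement $W^0$ is a
smooth variety with fundamental group $\Gamma$, and it is open in the projective
coarse space. A general linear section of dimension two lies in $W^0$. It has
the same fundamental group by~\cite[II.5.1]{GM}.
\end{proof}

\subsection{Braids}\label{ss:braids}
We refer to~\cite{FM}. Let $\Sigma$ be a compact oriented surface with one
boundary circle $\partial$, and let $D$ be a finite set of at least two marked
interior points. The braid group $\Br$ is the kernel of
$\Mod(\Sigma,D)\to\Mod(\Sigma)$. We write $T_c$ for the Dehn twist about a
simple closed curve $c$, and $\sigma_\alpha$ for the half twist along an arc
$\alpha$ joining two marked points. The half twists generate the kernel of the
natural surjection $\Br\to H_1(\Sigma;\Z)$.

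Let $\Delta$ be a disc containing $k$ marked points, and let $\tilde\Delta$ be
its double cover branched there. Put $V_\Delta=H_1(\tilde\Delta;\F_3)$. The
preimage of an arc $\alpha$ is a closed curve $\tilde\alpha$. The half twist
$\sigma_\alpha$ acts on $V_\Delta$ as the transvection $t(\tilde\alpha)$, where
$t(v)x=x+\langle x,v\rangle v$. We call $\Delta$ {\em odd} if $k\ge5$ is odd. In
this case $V_\Delta$ is symplectic, and the full twist acts as $-1$.

\begin{theorem}[Assion]\label{thm:assion}
For odd $k\ge5$ the map $B_k\to\Sp_{k-1}(\F_3)$ is surjective. Its kernel is
normally generated by the cube of a half twist and the square of the full twist
on five strands.
\end{theorem}

Indeed, by~\cite{As,Waj} the map is surjective with kernel normally generated by
elements of $B_5$. The quotient of $B_5$ by the cube of a half twist is
$\Z/3\times\Sp_4(\F_3)$, and the square of the full twist generates the first
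factor; see~\cite[\S2]{CM}.

A {\em chain} of vectors is a sequence in which exactly the consecutive members
have nonzero pairing. The case $k=7$ shows that the transvections along a chain
of six vectors generate the symplectic group of their span.

\section{A Pencil through a Nodal Curve}
The following pencil is used both in \S\ref{se:linked} and in
\S\ref{se:relations}.

\begin{proposition}\label{prop:pencil}
Let $X$ be a smooth projective variety with $b_1(X)=0$, and let $f\colon E\to X$
be a morphism from a nodal curve. There are a smooth projective surface
$S\supset E$, an extension $S\to X$ of $f$ inducing an isomorphism on $\pi_1$, a
smooth curve $E_0\subset S$, and a pencil $(C_u)_{u\in\proj^1}$ on $S$, as
follows. The divisor $C_\infty$ has support $E\cup E_0$, and each of its
components contains base points. Fix any base point $o$. Let $\Sigma$ be a
smooth member with a small disc around $o$ removed, and put $\Pi=\pi_1(\Sigma)$.
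\begin{enumerate}
\item[(i)] The curves $C_u$, $u\in\A^1$, are smooth at $o$ and have a nonzero
tangent vector there depending algebraically on $u$. They form a Lefschetz
fibration with nonseparating vanishing cycles $\delta_j\subset\Sigma$, and
$\pi_1(S)=\Pi/\ncl{\delta_j}$.
\item[(ii)] After a base change $u=s^{-\nu}$ the family is semistable at $s=0$.
Its vanishing curves $d_1,d_2,e_1,e_2,\ldots$ there are null-homotopic in $S$.
The curves $d_1,d_2$ cut $\Sigma$ into two connected pieces $\Sigma_E$ and
$\Sigma_0$, lying over $E$ and $E_0$, and the $e_i$ lie in $\Sigma_E$. The
specialization map $\pi_1(\Sigma_E)\to\pi_1(E)$ is surjective. The monodromy
around $s=0$ is
\begin{equation}\label{eq:monodromy}
T_{d_1}^{k_1}\,T_{d_2}^{k_2}\,T_\partial^{\,l}\prod_iT_{e_i}^{6l_i},
\qquad k_1\equiv1,\quad k_2\equiv-1\pmod6 .
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Embed $E$ over $f$ into $X\times\proj^k$, $k\ge3$. The embedding dimension of
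$E$ is two at finitely many points and one elsewhere. By~\cite[Theorem 7]{AK}, a
smooth projective variety of dimension at least three containing $E$ therefore
has a smooth ample hypersurface containing $E$. Repeating this gives a smooth
surface $S'\supset E$ with $\pi_1(S')=\pi_1(X)$.

Let $E_1,E_2,\ldots$ be the components of $E$. Choose an ample divisor $L$ on
$S'$ with $L+E$ very ample, and a general member of $|L+E|$. Blow up all its
intersection points with $E$, except for one on $E_1$ and one on $E_2$. Call the
result $S$, and the strict transforms $E_0$ and $E$. The divisor $E_0-E$ is
equivalent to the pullback of $L$. Hence $E_0^2>0$, and $E_0$ meets every curve
not contained in $E$.

Give the $E_i$, $i\ge0$, positive coefficients which decrease rapidly with the
distance from $E_0$ in the dual graph. The resulting divisor is ample by Nakai's
criterion. Rounding a large multiple of it, we obtain a very ample divisor
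$Z=\sum_{i\ge0}z_iE_i$ such that
$$
z_0\text{ is a power of }6,\qquad \gcd(z_i,6)=1\ \ (i>0),\qquad
z_1\equiv-z_2\pmod 6 .
$$
We may assume that $Z\cdot E_i\ge2$ for all $i$, and that smooth members of
$|Z|$ have positive genus. Let $\phi_\infty$ be an equation of $Z$, let $\phi$
be a general section, and put $C_u=\{\phi=u\phi_\infty\}$. Near a base point on
$E_i$ there are coordinates with $C_u=\{x=uy^{z_i}\}$. This gives the tangent
vector in~(i).

Away from the point $Z$, a general line through $Z$ in $|Z|$ meets the dual
variety transversally at smooth points. So we have a Lefschetz fibration over
$\A^1$. The vanishing cycles of $|Z|$ are conjugate up to sign and generate the
kernel of $H_1(C_u)\to H_1(S)$~\cite[Chapters 2, 3]{Voi}. Since $b_1(S)=0$, none
of them is null-homologous.

Remove the section $o$ from the total space over $\A^1$. The resulting surface
has fundamental group $\Pi/\ncl{\delta_j}$. It contains $S\setminus Z$ as a
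Zariski open subset, and it maps to $S$. A meridian of $E_i$ bounds a disc in
it, namely in $C_0$ around a base point other than $o$. Hence its fundamental
group is $\pi_1(S)$. This proves~(i).

Put $\nu=\prod_{i\ge0}z_i$ and normalize the surface
$\{\phi_\infty=s^\nu\phi\}$. At a base point on $E_i$ the normalization is given
by $x=w^{z_i}$, $y=s^{\nu/z_i}w$. So the part of the central fibre over $E_i$ is
a smooth cover of $E_i$ with a point of total ramification. It is therefore
irreducible, and its fundamental group surjects onto $\pi_1(E_i)$.

Over a point of $E_i\cap E_j$ lie $\gcd(z_i,z_j)$ nodes, each with an equation
$x'y'=s^{k}$, where $k=\nu/\mathrm{lcm}(z_i,z_j)$. Such a node contributes the
$k$-th power of a twist. For $i,j>0$ the exponent $k$ is divisible by $z_0$,
hence by $6$. Over each of the two points of $E\cap E_0$ there is one node. Their
exponents $\nu/z_0z_1$ and $\nu/z_0z_2$ are opposite units modulo~$6$, and we
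number them as in~\eqref{eq:monodromy}. The factor $T_\partial^l$ accounts for
the rotation of the tangent vector at $o$. The remaining claims follow from this
description of the central fibre.
\end{proof}

We denote by $T\subset\A^1$ the set of $u$ with $C_u$ smooth. By~(i) the
monodromy is a homomorphism $\pi_1(T)\to\Mod(\Sigma)$. It preserves the map
$\Pi\to\pi_1(S)$.

\section{Linked Subgroups}\label{se:linked}
\subsection{Models}
\begin{definition}
A {\em model} $(X,G)$ is a smooth projective variety $X$ with $b_1(X)=0$,
together with a residually finite quotient $G$ of $\pi_1(X)$. Let $\hat X\to X$
be the corresponding cover. A finitely generated subgroup $H\subseteq G$ is
{\em linked} if there is $\hat x\in\hat X$ such that, for each $h\in H$, the
points $\hat x$ and $h\hat x$ lie on a connected compact curve.
\end{definition}

Products of models are models, and products of linked subgroups are linked.
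Finitely generated subgroups of linked subgroups are linked.

\begin{lemma}\label{lem:words}
Let $F$ be a free group of finite rank and $F\to G$ a homomorphism with linked
image. There are a lift $\iota\colon F\to\pi_1(X)$ and a finitely normally
generated subgroup $N_X\subseteq\ker(\pi_1(X)\to G)$ with the following
property. For all nonempty words $w_1,\ldots,w_k$ which together involve every
generator, there is a nodal curve $E\to X$ such that
\begin{enumerate}
\item[(i)] $\pi_1(E)$ is the free product of the fundamental groups of the
components and a free group on loops $\ell_1,\ldots,\ell_k$;
\item[(ii)] $\ell_i$ maps to $\iota(w_i)$, and the images of the component groups
normally generate $N_X$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each generator choose a chain of smooth compact curves mapping to $\hat X$
which leads from $\hat x$ to its translate. Constant maps from $\proj^1$ are
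allowed as members. A path along the chain defines the value of $\iota$ on the
generator. The fundamental groups of the members die in $G$, and we let $N_X$ be
their normal closure. For each $w_i$ concatenate copies of these chains,
forwards or backwards. Attach both ends of each concatenation to one further
$\proj^1$, which is mapped to the base point.
\end{proof}

\begin{lemma}\label{lem:model}
Let $W$ be a smooth projective surface with $b_1(W)=0$, and let $U\subset W$ be
the complement of a normal crossing divisor. Let $\rho$ map $\pi_1(U)$ onto a
residually finite group $G$ so that all meridians have finite order. Let $B$ be
a connected union of boundary components $B_i$, with regular neighbourhood
$\mU$. Let $B_i^0$ be $B_i$ minus the crossing points, and assume that the
fundamental group of the normal circle bundle of each $B_i^0$ has finite image.
Then there is a model $(X,G)$ in which $\rho(\pi_1(\mU\cap U))$ is linked.
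\end{lemma}
\begin{proof}
The local fundamental groups at boundary points are abelian and generated by
meridians, so they have finite images. Hence the $G$-cover of $U$ extends to a
normal branched cover $\tilde W\to W$. Choose a finite quotient $\bar G$ of $G$
into which all these local images embed. Then $\tilde W$ is an unramified cover
of the projective $\bar G$-cover $W_1$ of $W$.

Let $W_2\to W_1$ be an equivariant resolution, and put
$\hat W=\tilde W\times_{W_1}W_2$. Let $Z$ be a simply connected smooth projective
variety with a free $\bar G$-action. Then
$$
X=(W_2\times Z)/\bar G=(\hat W\times Z)/G
$$
is smooth and projective, with $G$-cover $\hat W\times Z$. Invariant holomorphic
one-forms on $W_2$ descend to $W$, so $b_1(X)=0$.

The group $\rho(\pi_1(\mU\cap U))$ stabilizes a connected component of the
preimage of $B$ in $\tilde W$. The irreducible curves in this preimage have
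finite stabilizers, so they are compact. The preimage $\hat B$ of that component
in $\hat W$ is again a connected union of compact curves. Any two points of
$\hat B\times Z$ lie on a connected compact curve.
\end{proof}

\subsection{An Infinite Linked Group}
\begin{proposition}\label{prop:golod}
There is a model $(X,Q)$ such that $Q$ itself is linked and has finite quotients
which are $2$-groups of arbitrarily large order.
\end{proposition}
\begin{proof}
Take $U=M_{0,5}$ and $W=\overline M_{0,5}$. The group $\pi_1(U)$ is a semidirect
product of free groups of ranks three and two, with trivial action on homology.
So it has five generators $g_i$ and six defining relations, which lie in the
commutator subgroup of the free group. The boundary consists of ten rational
curves, each with three crossing points. The group of each of the ten circle
bundles is generated by two elements $x,y$ and a central meridian $\mu$.

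Substitute $g_i=1+X_i$ in the algebra of noncommutative power series in
$X_1,\ldots,X_5$ over $\F_2$. Let $A$ be its quotient by the closed ideal
generated by
\begin{itemize}
\item the six elements $r-1$, for the defining relations $r$;
\item for each boundary curve, $(\mu-1)^k$ and all $2^k$ products of $k$ factors
from $\{x-1,y-1\}$.
\end{itemize}
These elements have order at least $2$ and $k$, respectively. The
Golod--Shafarevich theorem for complete algebras~\cite[\S2]{Er} says that $A$ has
infinite dimension if
$$
1-5t+6t^2+10(2^k+1)t^k<0
$$
for some $t\in(0,1)$. This holds for $t=2/5$ and large $k$.

Let $Q$ be the image of $\pi_1(U)$ in $A^\times$. Its images modulo the powers of
the maximal ideal are finite $2$-groups. They separate the elements of $Q$.
Their orders are unbounded, because they span the corresponding quotients of
$A$. The ten circle bundle groups have finite image by construction.

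Apply Lemma~\ref{lem:model} with $B$ the whole boundary. Since $U$ is a smooth
affine surface, it has a handle decomposition with handles of index at most two.
Hence $\pi_1(\mU\cap U)\to\pi_1(U)$ is surjective.
\end{proof}

\subsection{Wreath Products}
The next result is the key to our construction.

\begin{theorem}\label{thm:wreath}
Let $(X,G)$ be a model and $H\subseteq G$ a linked subgroup. There are a model
$(X',G')$, a homomorphism $j\colon H\to G'$, and an element $v\in G'$ such that
$\langle j(H),v\rangle$ is linked and the following holds. For each finite
quotient $\bar G$ of $G$ there is a finite quotient $\bar G'$ of $G'$ with a
surjection $\bar G'\to\bar G$ such that
\begin{enumerate}
\item[(i)] this surjection maps the image of $j(H)$ isomorphically onto the
image $\bar H$ of $H$, compatibly with $j$;
\item[(ii)] the normal closure of $v$ in $\bar G'$ lies in its kernel and is the
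free module $\F_2[\bar G]v$, on which $\bar G'$ acts through $\bar G$.
\end{enumerate}
In particular, $\langle j(H),v\rangle$ has image $\F_2[\bar H]\rtimes\bar H$ in
$\bar G'$.
\end{theorem}
\begin{proof}
Multiply $X$ by a smooth projective variety with fundamental group
$\langle\omega\rangle=\Z/3$. Then $H\times\langle\omega\rangle$ is linked in
$G\times\langle\omega\rangle$. By Lemma~\ref{lem:words} there is a nodal curve
$E$ in the product whose fundamental group has image
$H\times\langle\omega\rangle$, and whose components have trivial image. Apply
Proposition~\ref{prop:pencil} with a base point $o\in E$.

Let $W\to S$ resolve the base points of the pencil, and remove from $W$ the
section $o$ and all fibres not over $T$. The resulting surface $U$ has
$\pi_1(U)=\Pi\rtimes\pi_1(T)$. The splitting is given by the tangent vector at
$o$, and the second factor maps trivially to $\pi_1(S)$.

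{\em The groups.} Given $\bar G$, let $N$ be the kernel of
$\Pi\to\bar G\times\langle\omega\rangle$. The module $N/\Phi(N)$ is the direct
sum of its $\omega$-invariants and a submodule $V$ on which
$1+\omega+\omega^2=0$. Dividing $\Pi/\Phi(N)$ by the invariants gives an
extension
$$
1\to V\to\bar\Pi\to\bar G\times\langle\omega\rangle\to1 .
$$
The monodromy acts on $\bar\Pi$, trivially on the quotient. Let $\bar G^+$ be the
semidirect product of $\bar\Pi$ with the image of $\pi_1(T)$ in
$\mathrm{Aut}(\bar\Pi)$. Let $G^+$ be the image of $\pi_1(U)$ in the product of
all $\bar G^+$. It is residually finite and maps onto
$G\times\langle\omega\rangle$. Denote by $G'$ and $\bar G'$ the kernels of the
maps from $G^+$ and $\bar G^+$ to $\langle\omega\rangle$.

{\em The model.} If $c\subset\Sigma$ is null-homotopic in $S$, then $c^2$ is
trivial in $\bar\Pi$, so $T_c^2$ acts trivially on $\bar\Pi$. By
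Proposition~\ref{prop:pencil}, the $2\nu$-th power of each local monodromy of the
pencil therefore acts trivially. A meridian of $W\setminus U$ is trivial in
$\pi_1(S)$, so its $2\nu$-th power lies in $V$. Thus its order divides $4\nu$,
for every $\bar G$.

Let $B$ be the part of the fibre at infinity which lies over $E$. It is
connected, and its components $B_i$ have trivial monodromy in
$G\times\langle\omega\rangle$. A nearby fibre contains a finite cover of
$B_i^0$. The fundamental group of this cover is finitely generated and maps into
$V$ for every $\bar G$, so it has finite image in $G^+$. Together with the
central meridian it generates a subgroup of finite index in the group of the
circle bundle over $B_i^0$. Hence the latter has finite image in $G^+$.

The \'etale triple cover of $W$ defined by $\omega$ has fundamental group
$\pi_1(X)$. Applying Lemma~\ref{lem:model} to it yields a model $(X',G')$. The
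surface $\Sigma_E$ lies in a neighbourhood of $B$. So, if $A\subseteq G^+$ is the
image of $\pi_1(\Sigma_E)$, then $A\cap G'$ is linked.

{\em The splitting.} The group $A$ maps onto $H\times\langle\omega\rangle$. The
kernel $A_0$ is elementary abelian, and $1+\omega+\omega^2$ annihilates it. Hence
$1-\omega$ is invertible on $A_0$. Fix a lift $c\in A$ of $\omega$. For $a\in A$
we have $aca^{-1}\in A_0c$, and so $aca^{-1}=ycy^{-1}$ for a unique $y\in A_0$.
Consequently the centralizer of $c$ in $A$ maps isomorphically onto
$H\times\langle\omega\rangle$. This defines $j$. The centralizer of $c$ in
$\bar\Pi$ meets $V$ trivially, which gives~(i).

Let $v\in A_0$ be the class of $\partial$. The conjugates of $\partial$ in
$N/\Phi(N)$ are the boundary circles of the cover of $\Sigma$ defined by $N$. The
only linear relation between them says that their sum vanishes, and this
relation is $\omega$-invariant. Thus $v$ generates a free module over
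$\F_2[\bar G][\omega]/(1+\omega+\omega^2)$, and in particular a free
$\F_2[\bar G]$-module. The monodromy fixes $\partial$ and acts trivially on
$\bar G$. This proves~(ii).
\end{proof}

\begin{corollary}\label{cor:visible}
Let $F$ be free of finite rank, let $F\to Q^k$ be a homomorphism, and let
$m\ge0$. There are a model $(X,G)$ and a homomorphism $F\to G$ with linked image
having the following property. If $\bar Q$ is a finite quotient of $Q$ and
$N=\ker(F\to\bar Q^k)$, then $\Phi^m(N)$ contains the kernel of $F\to\bar G$ for
some finite quotient $\bar G$ of $G$.
\end{corollary}
\begin{proof}
For $m=0$ take a power of the model of Proposition~\ref{prop:golod}. Suppose
that $\psi\colon F\to G$ works for $m$, and apply Theorem~\ref{thm:wreath} to
$H=\psi(F)$. For each basis element $x$ define $\psi_x\colon F\to G'$ by
$\psi_x(x)=v\,j\psi(x)$, and by $\psi_x(y)=j\psi(y)$ for the other basis elements
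$y$. The product of the $\psi_x$ has linked image in a power of $(X',G')$.

In the corresponding power of $\bar G'$ this product is the Magnus embedding
modulo two~\cite{Mag}. Its kernel is therefore $\Phi(N')$, where
$N'=\ker(F\to\bar G)$. Finally, $N'\subseteq\Phi^m(N)$ implies
$\Phi(N')\subseteq\Phi^{m+1}(N)$.
\end{proof}

\section{Encoding a Counter Machine}\label{se:machine}
For a nodal curve $f\colon E\to X$ and a character
$\eps\colon\pi_1(E)\to\{\pm1\}$ we put
\begin{equation}\label{eq:G}
G(f,\eps)=\big(\pi_1(X)\times\{\pm1\}\big)\big/\ncl{(f_*a,\eps(a))\mid a\in\pi_1(E)} .
\end{equation}
The image of $(1,-1)$ is a central element $\zeta$ with $\zeta^2=1$. In this
section we prove the following.

\begin{proposition}\label{prop:machine}
There are a smooth projective variety $X$ with $b_1(X)=0$, nodal curves
$f_n\colon E_n\to X$, and characters $\eps_n$, such that a finite presentation of
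$G_n=G(f_n,\eps_n)$ with generator $\zeta$ is computable from $n$, and
\begin{enumerate}
\item[(i)] if $n\in I_+$, then $\zeta\ne1$ in some finite quotient of $G_n$;
\item[(ii)] if $n\in I_-$, then $\zeta=1$ in $G_n$.
\end{enumerate}
\end{proposition}

\subsection{Counters}
Fix a finite generating set $\mathcal S$ of $Q$. Let $F_1$ be the free group on
letters $s$ and $\ell_s$, for $s\in\mathcal S$, and one more letter $\ell$. Map
it onto $Q$ by sending $\ell_s$ and $\ell$ to $1$. In $\F_2[F_1]$ put
$$
u=\sum_{s\in\mathcal S}s(\ell_s-1),\qquad z=\ell-1 .
$$

\begin{lemma}\label{lem:counter}
For each $k$ there are a finite $2$-group $\bar Q$, which is a quotient of $Q$,
a finite $\F_2[F_1]$-module $W$, and $e_0,\ldots,e_k\in W$ such that
$$
ue_0=0,\quad ze_0\ne0,\qquad ue_m=e_{m-1},\quad ze_m=0\quad(0<m\le k).
$$
The image of $F_1$ in $\GL(W)$ is an extension of $\bar Q$ by an elementary
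abelian $2$-group.
\end{lemma}
\begin{proof}
If $\bar Q$ is large, it contains distinct elements $g_0,\ldots,g_k$ with
$g_{i+1}=s_ig_i$ and $s_i\in\mathcal S$. Let
$\Lambda=\F_2[y_0,\ldots,y_k]/(y_0^2,\ldots,y_k^2)$ and
$W=\Lambda\otimes\F_2[\bar Q]$. The letters $s$ act by left multiplication on
$\bar Q$. The letter $\ell_s$ multiplies $\Lambda\otimes g_i$ by $1+y_i$ if $i<k$
and $s=s_i$. The letter $\ell$ multiplies $\Lambda\otimes g_k$ by $1+y_k$. On all
other summands these letters act trivially. Their conjugates commute and have
order at most two. Take $e_m=y_0\cdots y_{k-m-1}\otimes g_{k-m}$.
\end{proof}

By~\cite{Min} there is a deterministic machine with two counters which, started
in state $q_0$ with counters $(2^n,0)$, halts in state $q_\pm$ if $n\in I_\pm$.
Each nonhalting state $q$ has one instruction, of one of the forms
\begin{enumerate}
\item[(a)] add one to counter $i$ and go to $q'$;
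\item[(b)] if counter $i$ is positive, subtract one and go to $q'$; otherwise go
to $q''$.
\end{enumerate}
We add a third counter, the clock, which starts at zero and increases by one at
every step.

Put $\mD=F_1^3$, and let $u_i,z_i\in\F_2[\mD]$ be the copies of $u,z$ in the
$i$-th factor. Let $M$ be the $\F_2[\mD]$-module with a generator $x_q$ for each
state, the relation $x_{q_-}=0$, and for the instructions the relations
\begin{equation}\label{eq:module}
\text{(a)}\ \ x_q=u_iu_3x_{q'},\qquad\qquad
\text{(b)}\ \ u_ix_q=u_3x_{q'},\quad z_ix_q=z_iu_3x_{q''} .
\end{equation}
Assign to the configuration $(q,m_1,m_2,m_3)$ the element
$z_1z_2z_3u_1^{m_1}u_2^{m_2}u_3^{m_3}x_q$. Let $\xi_n\in M$ belong to
$(q_0,2^n,0,0)$.

\begin{lemma}\label{lem:module}
If $n\in I_-$, then $\xi_n=0$. If $n\in I_+$, there is a homomorphism
$M\to W^{\otimes3}$, with $W$ as in Lemma~\ref{lem:counter}, which does not kill
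$\xi_n$.
\end{lemma}
\begin{proof}
By~\eqref{eq:module}, consecutive configurations give the same element. This
proves the first claim.

Let $n\in I_+$. Let $\mathcal C$ be the connected component of the initial
configuration in the undirected graph of transitions. All its members lead to
the same halting configuration, so none has state $q_-$. The clock bounds the
length of the runs ending there, and a configuration has finitely many
predecessors. Hence $\mathcal C$ is finite. Choose $k$ larger than all counters
in $\mathcal C$, and set
$$
x_q\longmapsto\sum_{(q,m_1,m_2,m_3)\in\mathcal C}e_{m_1}\otimes e_{m_2}\otimes e_{m_3}.
$$
The relations~\eqref{eq:module} hold because a configuration lies in
$\mathcal C$ iff its successor does. The image of $\xi_n$ is
$(ze_0)^{\otimes3}\ne0$.
\end{proof}

\subsection{A Finite Presentation}
\begin{lemma}\label{lem:K}
There are a finitely presented group $K=F/\ncl{r_1,\ldots,r_p}$, a homomorphism
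$F\to Q^6$, and words $w_n\in F$ computable from $n$, as follows. If $n\in I_-$,
then $w_n=1$ in $K$. If $n\in I_+$, then $w_n\ne1$ in a finite $2$-group
$\bar K$, which is a quotient of $K$ and of $F/\Phi^3(N)$, where
$N=\ker(F\to\bar Q^6)$ for some finite quotient $\bar Q$ of $Q$.
\end{lemma}
\begin{proof}
Denote the two copies of $g\in\mD$ in $\mD\times\mD$ by $g'$ and $g''$. To a
finite presentation of $\mD\times\mD$ add generators $a_q,b_q,c$ and the
relations
$$
[a_q,g'']=[b_q,g']=[c,g'g'']=1,\qquad [a_q,b_r]=[a_q,c]=a_q^2=1,\qquad
a_q=[b_q,c],
$$
for all states $q,r$ and all generators $g$ of $\mD$. Write ${}^gx=gxg^{-1}$.
Conjugating by $g'h''$ and by $g'g''$ shows that ${}^{g'}a_q$ commutes with
${}^{h''}b_r$ and with $c$, for all $g,h\in\mD$. Hence it commutes with
${}^{h'}a_r=[{}^{h''}b_r,c]$. So the elements ${}^{g'}a_q$ generate an
$\F_2[\mD]$-module.

Define $K$ by adding the relations of $M$, with $a_q$ in place of $x_q$. Let
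$w_n$ be a word expressing $\xi_n$ in the same way. Then $w_n=1$ for $n\in I_-$.
The map $F\to Q^6$ is the natural one on the generators of $\mD\times\mD$, and
it kills $a_q,b_q,c$.

For $n\in I_+$ let $\bar M=W^{\otimes3}$ be as in Lemma~\ref{lem:module}. Let
$\mD\times\mD$ act on $\bar M\oplus\bar M$ factor by factor. Put
$c(x,y)=(x+y,y)$, and let $a_q,b_q$ be the translations by $(x_q,0)$ and
$(0,x_q)$. This is an action of $K$ in which $w_n$ is a nonzero translation.
Let $\bar K$ be its image.

The group $\Phi(N)$ acts trivially on the two diagonal blocks, by
Lemma~\ref{lem:counter}. So $\Phi^2(N)$ acts by translations, and $\Phi^3(N)$
acts trivially. Since $\bar Q$ is a $2$-group, so is $\bar K$.
\end{proof}

\noindent{\em Proof of Proposition~\ref{prop:machine}.}\quad
Let $F\to G_0$ be given by Corollary~\ref{cor:visible} with $k=6$ and $m=3$.
Apply Theorem~\ref{thm:wreath} to the square of that model and to the image of
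$F\times F$. We obtain a model $(X,G)$ and a homomorphism
$F*F*\langle v\rangle\to G$ with linked image, whose restriction to $F*F$ factors
through $F\times F$. Write $x',x''$ for the two copies of $x\in F$.

Apply Lemma~\ref{lem:words} to the words
\begin{equation}\label{eq:words}
[x',y''],\qquad[v,x'x''],\qquad[v,r_i'],\qquad[v,w_n'],
\end{equation}
where $x,y$ run through the basis of $F$. This gives $E_n$. Let $\eps_n$ be $-1$
on the last loop, and trivial on the other loops and on the components. Then
$G_n$ arises from a fixed finitely presented group by adding the relation
$[v,w_n']=\zeta$. So its presentation is computable.

In $G_n$ the two copies of $F$ commute. The centralizer of $v$ contains all
$x'x''$ and $r_i'$. Hence it contains all conjugates of the $r_i'$ by the first
copy of $F$. If $n\in I_-$, it therefore contains $w_n'$, and $\zeta=1$.

Let $n\in I_+$. Choose a finite quotient $\bar G_0$ of $G_0$ such that
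$F\to\bar K$ factors through the image of $F$ in $\bar G_0$. Put
$\bar G=\bar G_0\times\bar G_0$, and let $\bar G'$ be the finite quotient of $G$
provided by Theorem~\ref{thm:wreath}.

Let $N_1$ be the normal closure of $w_n$ in $\bar K$. As $\bar K$ is a $2$-group,
$N_0=[N_1,\bar K]N_1^2$ has index two in $N_1$, and $w_n\notin N_0$. For $i=0,1$
let $H_i\subseteq\bar G$ be the image of
$$
\{(g,h)\in F\times F\mid gh^{-1}\text{ maps into }N_i\}.
$$
Then $H_0$ has index two in $H_1$. It contains the $x'x''$ and the $r_i'$, while
$w_n'\in H_1\setminus H_0$.

In each left coset of $H_1$ select one of its two $H_0$-cosets. Let
$\psi\colon\F_2[\bar G]\to\F_2$ be the linear extension of the characteristic
function of the selected cosets. For $g\in\bar G$ and $h\in H_1$ we have
$\psi(g(1+h))=1$ iff $h\notin H_0$. So $\psi$ is $\bar G$-invariant on the left
ideal $J_1$ generated by all $1+h$, $h\in H_1$. Put $J_0=J_1\cap\ker\psi$. Then
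$J_0v$ is normal in $\bar G'$, and $J_1v/J_0v$ is central of order two.

We have $[v,h]=(1+h)v$. Hence the first three kinds of words
in~\eqref{eq:words} are trivial in $\bar G'/J_0v$, and the last one is the
central involution. The subgroup $N_X$ dies already in $G$. Thus $\bar G'/J_0v$
is a finite quotient of $G_n$ in which $\zeta\ne1$. \qed

\section{Imposing Relations}\label{se:relations}
We now pass from the groups~\eqref{eq:G} to projective groups. We state the
outcome as a finite list of equations, so that an algorithm can search for it.

\begin{definition}\label{def:certificate}
Let $G$ be given by a finite presentation, in which the generator $\zeta$ is
central with $\zeta^2=1$. Put $R=\F_3[G]/(\zeta+1)$. A {\em certificate} for $G$
on a surface $Y$ consists of
\begin{itemize}
\item a finitely presented group $\Gamma$, and an isomorphism of $\pi_1(Y)$ with
a subgroup $\Gamma_0\subseteq\Gamma$ of finite index;
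\item a finitely generated subgroup $\Lambda\subseteq\Gamma$, an element
$s\in\Gamma$, and elements $\lambda_x,\lambda'_x\in\Gamma$ for each generator
$x$ of $G$;
\item a homomorphism $\rho\colon\Gamma\to\GL_k(R)$.
\end{itemize}
Extend $x\mapsto\lambda_x$ multiplicatively to words. We require:
\begin{enumerate}
\item[(C1)] all $\lambda_x,\lambda'_x$ normalize $\Lambda$, and
$[\lambda_x,\lambda'_y]\in\Lambda$ for all $x,y$;
\item[(C2)] $s$ commutes with $\Lambda$, with all $\lambda_x\lambda'_x$, and with
$\lambda_r$ for all relators $r$;
\item[(C3)] $\Gamma_0$ lies in the normal closure of $[\lambda_\zeta,s]$;
\item[(C4)] $u(\rho(\gamma)-1)u'=1$ for some $\gamma\in\Gamma_0$, some row $u$,
and some column $u'$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:certificate}
Let $X$ be smooth and projective with $b_1(X)=0$. Every finite presentation of a
group $G=G(f,\eps)$ having $\zeta$ as a generator admits a certificate on a
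smooth projective surface over $\overline\Q$.
\end{theorem}

The proof occupies the rest of this section.

\subsection{The Group}
Apply Proposition~\ref{prop:pencil} with a base point $o\in E_0$. Consider the
variety of pairs $(u,D)$, where $u\in T$ and $D$ is a set of ten points of
$C_u\setminus\{o\}$. Its fundamental group $\mM$ is an extension
$$
1\to\Br\to\mM\to\pi_1(T)\to1,
$$
and it acts on $\Br$ through a homomorphism $\mM\to\Mod(\Sigma,D)$. We choose the
base point with $u$ near infinity and $D\subset\Sigma_0$.

Choose a character $\chi\colon\pi_1(\Sigma\setminus D)\to\{\pm1\}$ which is $-1$
around each marked point, and which is the pullback of $\eps$ on $\Sigma_E$. It
is trivial on $\partial$, on $d_1,d_2$, and on the $e_i$. The group $\Br$
permutes transitively the characters which are $-1$ around each marked point. It
acts on them by translation, through $H_1(\Sigma;\Z/2)$ and the intersection
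pairing. Let $\mP\subseteq\mM$ be the stabilizer of $\chi$. It is the
fundamental group of a finite \'etale cover $U$, and it surjects onto $\pi_1(T)$.

Let $\mF$ be the local system of free $R$-modules of rank one on
$\Sigma\setminus D$ with holonomy $g\mapsto\chi(g)[g]$, where $[g]$ is the image
of $(g,1)$ in $G$. By~\eqref{eq:G} it is trivial on $\Sigma_E$. Put
$V=H_1(\Sigma\setminus D;\mF)$. This module is free of finite rank: the surface
retracts to a bouquet of circles, one of which has holonomy $-1$, and $-2$ is a
unit. Mapping classes preserving the holonomy act on $\mF$, normalized at
$\partial$. So we obtain $\rho\colon\mP\to\GL(V)$.

\begin{lemma}\label{lem:rho}
\begin{enumerate}
\item[(i)] Let the simple curve $c$ be null-homotopic in $S$. Then $T_c^3$ acts
trivially on $V$ if $\chi(c)=1$, and $T_c^2$ acts trivially if $\chi(c)=-1$.
\item[(ii)] $T_{d_1}$ and $T_{d_2}$ act in the same way, and $T_\partial$ acts
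trivially.
\item[(iii)] For an odd disc $\Delta$ we have
$V=(V_\Delta\otimes R)\oplus V'$. Braids in $\Delta$ act naturally on the first
summand and trivially on the second.
\item[(iv)] Every loop at infinity of $U$ has finite order under $\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $c$ has trivial holonomy, then $T_c^k$ adds to a cycle $k$ copies of $c$, with
coefficient the signed sum of the coefficients at its crossings with $c$. If $c$
has holonomy $-1$, then $H_*(c;\mF)=0$. So all classes are represented away from
$c$, where $T_c^2$ is the identity on $\mF$. This proves~(i). The same vanishing
for $c=\partial\Delta$ and the Mayer--Vietoris sequence give~(iii).

Trivialize $\mF$ on $\Sigma_E$. Then $d_1$ and $d_2$, oriented in parallel, are
homologous with any coefficient, and each cycle has the same crossing sum with
both. Cycles can be moved away from $\partial$. This proves~(ii).

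By semistable reduction, a power of a loop at infinity acts as a product of
twists about disjoint vanishing curves and $\partial$. These curves are
null-homotopic in the total space of a regular semistable model. This space has
a meromorphic map to $S$, which is defined off finitely many points. So the
curves are null-homotopic in $S$, and (iv) follows from~(i).
\end{proof}

Let $\Gamma$ be the quotient of $\mP$ by all loops at infinity in $\ker\rho$. By
Lemma~\ref{lem:orbifold} it is a projective group, and $\rho$ factors through it.

\begin{lemma}\label{lem:relations}
The following hold in $\Gamma$.
\begin{enumerate}
\item[(i)] The braid group of an odd disc $\Delta$ maps to $\Gamma$ through
$\Sp(V_\Delta)$.
\item[(ii)] Let $\delta\subset\Sigma\setminus D$ be isotopic to $\delta_j$ in
$\Sigma$. The corresponding generator of $\pi_1(T)$ has a lift $\tau\in\mM$
acting as $T_\delta$, such that $\tau^3=1$ if $\chi(\delta)=1$, and $\tau^2=1$ if
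$\chi(\delta)=-1$. The same holds for all $\Br$-conjugates of $(\tau,\delta)$.
\item[(iii)] Let the arc $\alpha$ meet each of $d_1,d_2,e_1,e_2,\ldots$
transversally and at most once. Then
$\sigma_{T_{d_1}\alpha}=\sigma_{T_{d_2}\alpha}$.
\end{enumerate}
\end{lemma}
\begin{proof}
A half twist and a full twist on five strands arise from collisions of marked
points. So they are loops at infinity, and (i) follows from
Theorem~\ref{thm:assion} and Lemma~\ref{lem:rho}(iii).

For (ii), let $u$ circle a critical value while $D$ stays away from the node.
This loop at infinity acts as a twist about a curve isotopic to $\delta_j$ in
$\Sigma$. All such curves are $\Br$-conjugate, since $\delta_j$ does not
separate. Now use Lemma~\ref{lem:rho}(i).

For (iii), let $s$ circle zero in the semistable model at infinity, while the
marked points follow sections through the component over $E_0$. This loop $\mu$
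acts as~\eqref{eq:monodromy}. By Lemma~\ref{lem:rho} it lies in $\ker\rho$, so
$\mu=1$ in $\Gamma$.

Next let $c$ be a vanishing curve at infinity which $\alpha$ meets. It does not
separate $\Sigma$, because both ends of $\alpha$ lie in $\Sigma_0$. Let $xy=s^k$
be the equation of its node, and move one marked point $P$ into this
neighbourhood. Consider two loops at infinity with the same base point,
parametrized by a small circle in $w$. In both of them $s$ is proportional to
$w^6$. In the first $x(P)$ is constant, and in the second it is proportional to
$w^6$.

Both loops, and all their conjugates, act as products of sixth powers of twists
about curves that are null-homotopic in $S$. So they lie in $\mP$ and die in
$\Gamma$. Their quotient is the braid which moves $P$ six times around $c$.
Conjugating by $\Br$, we conclude that $(T_cT_{c'}^{-1})^6=1$ in $\Gamma$
whenever $c$ and $c'$ bound an annulus with exactly one marked point.

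Take for $c'$ the curve obtained by sliding $c$ along $\alpha$ over one of its
endpoints. It is disjoint from $\alpha$, so
$\sigma_{T_c^6\alpha}=\sigma_\alpha$. This applies equally to all arcs obtained
from $\alpha$ by twists about the vanishing curves. By~\eqref{eq:monodromy} the
arc $\mu T_{d_2}\alpha$ differs from $T_{d_1}\alpha$ by sixth powers of such
twists. Hence
$\sigma_{T_{d_2}\alpha}=\sigma_{\mu T_{d_2}\alpha}=\sigma_{T_{d_1}\alpha}$.
\end{proof}

\begin{lemma}\label{lem:finiteindex}
All half twists are conjugate in $\Gamma$. The normal subgroup $\Gamma_0$ which
they generate has finite index.
\end{lemma}
\begin{proof}
The group $\Br$ is transitive on arcs. Moving a third point in the complement of
an arc realizes every class in $H_1(\Sigma;\Z/2)$. So $\Br\cap\mP$ is transitive
too.

Modulo half twists, $\Br$ becomes $H=H_1(\Sigma;\Z)$, and $\Br\cap\mP$ becomes
$2H$. The image of $\mP$ is generated by $2H$ and by lifts $\tau_j$ as in
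Lemma~\ref{lem:relations}(ii), chosen with $\chi(\delta)=1$. Pick $h\in H$ with
$\langle h,\delta_j\rangle=1$. Conjugation by $h$ changes the sign of
$\chi(\delta)$. Hence both $\tau_j^3$ and
$h\tau_j^2h^{-1}=(\pm2\delta_j)\tau_j^2$ die in $\Gamma/\Gamma_0$.

It follows that $\Gamma/\Gamma_0$ is generated by $2H$, so it is abelian. Then
$[\tau_j,2h]=\pm2\delta_j$ dies as well. Therefore $\Gamma/\Gamma_0$ is a
quotient of $2H/\langle2\delta_j\rangle\simeq H_1(S;\Z)$, which is finite.
\end{proof}

\subsection{Transvections between Two Discs}
We have to find the relations of $G$ inside $\Gamma$. Let
$\tilde\Sigma\to\Sigma$ be the branched double cover defined by $\chi$. Fix
disjoint discs $\Delta_A,\Delta_B\subset\Sigma_0$, each with three marked points.
Join the points of $\Delta_A$ by two consecutive arcs, and let $a_1,a_2$ be the
classes modulo three of their oriented preimages in $\tilde\Sigma$. Let $P_A$ be
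the endpoint of the second arc which is not on the first. Define $b_1,b_2,P_B$
in the same way for $\Delta_B$.

Let $\gamma$ be an embedded path from $\Delta_A$ to $\Delta_B$ which otherwise
avoids these discs and $D$. A regular neighbourhood $\Delta_\gamma$ of
$\Delta_A\cup\gamma\cup\Delta_B$ is a disc with six marked points. For
$\eta=\pm1$ and an odd disc $\Delta\supset\Delta_\gamma$ we define
$$
s_\gamma^\eta\in\Gamma\quad\text{as the image of}\quad
t(a_1+\eta b_1)\in\Sp(V_\Delta).
$$
Suppose that $\beta\in\mP$ acts by a diffeomorphism which fixes both discs
pointwise. A lift of it to $\tilde\Sigma$ multiplies $a_1$ and $b_1$ by signs.
We write $\sgn\beta$ for their product.

\begin{lemma}\label{lem:s}
The element $s_\gamma^\eta$ does not depend on $\Delta$. It is unchanged by
isotopies of $\gamma$ outside $\Delta_A\cup\Delta_B$, even if they cross marked
points or move the ends along the boundary circles. For $\beta$ as above,
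$$
\beta s_\gamma^\eta\beta^{-1}=s_{\beta\gamma}^{\eta\,\sgn\beta}.
$$
\end{lemma}
\begin{proof}
Joining $P_A$ to $P_B$ along $\gamma$ gives a chain $v_1,\ldots,v_5$ in
$\Delta_\gamma$, with $v_1=a_1$, $v_5=\pm b_1$, and
$\langle v_i,v_{i+1}\rangle=1$. Powers of $t(v_i)$ change the $i$-th coordinate
of $\sum x_jv_j$ arbitrarily, provided that $x_{i-1}\ne x_{i+1}$, where
$x_0=x_6=0$. Changing the coordinates $2,3,4,5$ in turn, we pass from
$(1,0,0,0,0)$ to $(1,1,-1,1,\pm1)$. Changing then $2,3,4$, we reach
$(1,0,0,0,\pm1)$.

So $t(a_1+\eta b_1)$ is represented by a braid in $\Delta_\gamma$, and the same
braid works for every $\Delta$. This proves the first claim. Two paths passing
on either side of a marked point lie in a common disc with seven points, which
proves the second. The third follows from naturality and $t(v)=t(-v)$.
\end{proof}

Fix a path $\gamma_0$ and put $s=s_{\gamma_0}^+$. We base $\Pi$ at $\Delta_A$,
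and use $\gamma_0$ to identify it with the group based at $\Delta_B$.

Remove the interiors of $\Delta_A$ and $\Delta_B$ from $\Sigma$. Let $\mB^+$ be
the group of mapping classes of this surface, with its four marked points, which
become trivial in $\Mod(\Sigma)$. It maps to $\Br$. Let $\mB\subseteq\mB^+$ be
the preimage of $\mP$. An element $\beta\in\mB$ drags the two discs along loops.
This gives $g,h\in\Pi$ such that $\beta\gamma$ is homotopic in $\Sigma$ to
$g\gamma h^{-1}$. We get a homomorphism
$$
\theta\colon\mB\to\Pi\times\Pi\times\{\pm1\},\qquad
\beta\mapsto(g,h,\sgn\beta).
$$

\begin{lemma}\label{lem:theta}
The map $\theta$ is surjective. The image $\Lambda$ of $\ker\theta$ in $\Gamma$
is finitely generated and commutes with $s$.
\end{lemma}
\begin{proof}
Forget the four points and shrink the discs. This maps $\mB^+$ onto the pure
braid group $P_2(\Sigma)$. The kernel $\mK^+$ is generated by the braid group of
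the four points and the twists $T_A,T_B$ about the discs. In particular it is
finitely generated.

Moving one of the four points realizes any class in $H_1(\Sigma;\Z/2)$, and
$\sgn T_A=\sgn T_B=-1$. Hence $\mB\to P_2(\Sigma)\times\{\pm1\}$ is surjective,
and so is $\theta$. The kernel $\mK$ of this surjection has finite index in
$\mK^+$. It commutes with $s$ by Lemma~\ref{lem:s}.

The kernel of $P_2(\Sigma)\to\Pi\times\Pi$ is normally generated by the twist
$T_{AB}$ about $\Delta_{\gamma_0}$, which has sign $+1$. So it suffices to show
that $T_{AB}$ lies in the image of $\mK$ in $\Gamma$. Enlarge $\Delta_{\gamma_0}$
to a disc $\Delta$ containing one more marked point $P$. The lantern relation
reads
$$
T_{\partial\Delta}T_AT_B=T_{AB}T_{BP}T_{AP},
$$
where the last two twists are about suitable curves enclosing one disc and $P$.
The elements $T_{AP}$, $T_{BP}$, and $T_AT_B$ lie in $\mK$. In $\Sp(V_\Delta)$,
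and hence in $\Gamma$, we have $T_{\partial\Delta}^2=1$ and $T_{AB}^3=1$. Modulo
the image of $\mK$, the order of $T_{AB}$ thus divides both two and three.
\end{proof}

Consequently $\Pi\times\Pi\times\{\pm1\}$ acts on the set of $\mB$-conjugates of
$s$. The elements $(g,g,1)$ fix $s$, as one sees by dragging all of
$\Delta_{\gamma_0}$ along $g$. It follows that
$$
\mN=\{(g,\eta)\mid(g,1,\eta)\text{ fixes }s\}
$$
is a normal subgroup of $\Pi\times\{\pm1\}$. Up to the isotopies of
Lemma~\ref{lem:s}, every $\gamma$ has the form $\beta\gamma_0$ with
$\beta\in\mB$. So $s_\gamma^\eta=(\gamma\gamma_0^{-1},1,\eta)\cdot s$, and
therefore
\begin{equation}\label{eq:criterion}
s_\gamma^\eta=s_{\gamma'}^{\eta'}\quad\Longrightarrow\quad
(\gamma'\gamma^{-1},\eta\eta')\in\mN .
\end{equation}

\begin{proposition}\label{prop:kernel}
The group $\mN$ contains the kernel of $\Pi\times\{\pm1\}\to G$.
\end{proposition}
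\begin{proof}
Represent $\delta_j$ by a curve $\delta$ which misses the two discs, and let
$\gamma$ cross it once. By sliding $\delta$ over a marked point we can give
$\chi(\delta)$ either sign. Put $k=3$ if $\chi(\delta)=1$, and $k=2$ otherwise.
Then $T_\delta^k$ has a lift to $\tilde\Sigma$ which is the identity away from
$\delta$, so its sign is $+1$. Lemmas~\ref{lem:relations}(ii) and~\ref{lem:s}
give $s_\gamma^+=s_{T_\delta^k\gamma}^+$. By~\eqref{eq:criterion}, $\mN$ contains
$(\delta_j^3,1)$ and $(\delta_j^2,1)$, and hence $(\delta_j,1)$. So it contains
the kernel of $\Pi\to\pi_1(S)$.

It remains to prove that $(g,\chi(g))\in\mN$ for all $g\in\pi_1(\Sigma_E)$. Choose
disjoint arcs $\alpha$ and $\beta$ which start at $P_A$ and $P_B$, leave their
discs without meeting the arcs inside, cross $\Sigma_E$ once from $d_1$ to $d_2$,
and end at two further marked points. We choose $\alpha$ so that it meets each
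$e_i$ at most once. Let $\ell$ be a loop formed by $\alpha\cap\Sigma_E$,
$\beta\cap\Sigma_E$, and segments of $d_1$ and $d_2$.

Put $\alpha_i=T_{d_i}\alpha$. This arc crosses $\beta$ exactly once, near $d_i$.
So $\Delta_A\cup\alpha_i\cup\beta\cup\Delta_B$ lies in a disc $\Delta_i$ with
nine marked points. In $V_{\Delta_i}$ we have the chain
\begin{equation}\label{eq:chain}
a_1,\ a_2,\ \tilde\alpha_i,\ \tilde\beta,\ b_2,\ b_1 ,
\end{equation}
where $\tilde\alpha_1$ and $\tilde\alpha_2$ are oriented alike near $P_A$.

The only pairing in~\eqref{eq:chain} which can depend on $i$ is
$\langle\tilde\alpha_i,\tilde\beta\rangle=\pm2$. Each of the oriented curves
$\tilde\alpha,\tilde\beta$ consists of one lift of its arc traversed forwards and
one traversed backwards. The sign of the pairing records whether the two forward
lifts cross the same lift of $d_i$. Hence the pairings for $i=1$ and $i=2$ differ
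by the factor $\kappa=\chi(\ell)$. Multiplying the last three vectors of the
second chain by $\kappa$ therefore makes the two chains isometric.

By \S\ref{ss:braids}, the element $t(a_1+b_1)\in\Sp(V_{\Delta_1})$ is a word in
the six transvections of the first chain. The same word in those of the second
chain is $t(a_1+\kappa b_1)\in\Sp(V_{\Delta_2})$. But the six half twists are the
same in $\Gamma$ for both chains, by Lemma~\ref{lem:relations}(iii). Thus
$$
s_{\gamma_1}^+=s_{\gamma_2}^\kappa,
$$
where $\gamma_i$ follows $\alpha_i$ up to the crossing and then returns along
$\beta$ to $\Delta_B$. The loop $\gamma_2\gamma_1^{-1}$ is conjugate to $\ell$,
up to insertions of $d_1$ and $d_2$. These two curves are trivial in $\pi_1(S)$.
So \eqref{eq:criterion} gives $(\ell,\chi(\ell))\in\mN$.

Finally we vary $\beta\cap\Sigma_E$. First take it parallel to $\alpha$. Then take
its band sums with the standard simple generators of the surface obtained by
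cutting $\Sigma_E$ along $\alpha$. The resulting loops $\ell$, together with
$d_1$ and $d_2$, normally generate $\pi_1(\Sigma_E)$. This group surjects onto
$\pi_1(E)$, and $\chi$ is the pullback of $\eps$ on it. The claim follows.
\end{proof}

\noindent{\em Proof of Theorem~\ref{thm:certificate}.}\quad
We have constructed $\Gamma$, $\Gamma_0$, $\Lambda$, $s$, and $\rho$. The group
$\Gamma_0$ has finite index in a projective group. So it is the fundamental group
of a smooth projective surface over $\overline\Q$.

Lift each generator $x$ of $G$ to $(g_x,\eta_x)\in\Pi\times\{\pm1\}$, taking
$(1,-1)$ for $\zeta$. Let $\lambda_x$ and $\lambda'_x$ be the images of elements
of $\mB$ which $\theta$ maps to $(g_x,1,\eta_x)$ and $(1,g_x,\eta_x)$. Then (C1)
and (C2) follow from Lemma~\ref{lem:theta} and Proposition~\ref{prop:kernel}.

The commutator $[\lambda_\zeta,s]$ is the image of $t(a_1-b_1)t(a_1+b_1)^{-1}$.
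This is a noncentral element of the quasisimple group $\Sp_6(\F_3)$, so it
normally generates that group. Hence the normal closure of $[\lambda_\zeta,s]$
contains a half twist, and Lemma~\ref{lem:finiteindex} gives (C3). A half twist
satisfies (C4) by Lemma~\ref{lem:rho}(iii). \qed

\section{Finding the Surfaces}
The algorithm does not have to carry out the geometric constructions above. It
only needs to know that a certificate exists, because every certificate has the
required consequences.

\begin{lemma}\label{lem:sound}
Let $Y$ carry a certificate for $G$. If $\zeta=1$ in $G$, then $\pi_1(Y)=1$. If
$\zeta\ne1$ in a finite quotient of $G$, then $\pi_1(Y)$ has a nontrivial finite
quotient.
\end{lemma}
\begin{proof}
Let the group generated by $\Lambda$ and all $\lambda_x,\lambda'_x$ act by
conjugation on the orbit of $s$. By (C1) and (C2), $\Lambda$ acts trivially. So
the actions of $\lambda_x$ and $\lambda'_y$ commute, and
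$\lambda_x^{\mp1}\cdot s=(\lambda_x')^{\pm1}\cdot s$. If $\lambda_w$ fixes $s$,
then
$$
\lambda_x^{\pm1}\lambda_w\lambda_x^{\mp1}\cdot s
=\lambda_x^{\pm1}(\lambda'_x)^{\pm1}\lambda_w\cdot s=s .
$$
Thus the words $w$ with $\lambda_w\cdot s=s$ form a normal subgroup of the free
group, and this subgroup contains the relators. If $\zeta=1$ in $G$, then
$[\lambda_\zeta,s]=1$, and $\Gamma_0=1$ by (C3).

If $\zeta\ne1$ in the finite quotient $\bar G$, then
$\bar R=\F_3[\bar G]/(\zeta+1)$ is a nonzero finite quotient ring of $R$. By (C4)
the image of $\Gamma_0$ in $\GL_k(\bar R)$ is nontrivial.
\end{proof}

\noindent{\bf Algorithm Surface}

\medskip
\noindent{\tt input} $n\in\N$.
\begin{enumerate}
\item Compute the presentation of $G_n$ from Proposition~\ref{prop:machine}.
\item Enumerate all smooth connected projective surfaces $Y$ over $\overline\Q$,
together with all data as in Definition~\ref{def:certificate} and all finite
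derivations of the required identities.
\item {\tt output} the first $Y$ for which a certificate for $G_n$ has been
verified.
\end{enumerate}

\begin{proposition}\label{prop:algorithm}
The algorithm Surface can be implemented and halts on every input.
\end{proposition}
\begin{proof}
Surfaces and presentations of their fundamental groups can be enumerated by
\S\ref{ss:basics}. Subgroups of finite index in a finitely presented group can
be enumerated together with presentations, by the Reidemeister--Schreier method.
An isomorphism is given by two mutually inverse maps on generators. The
homomorphism $\rho$ is given by finitely many matrices and their inverses.

That these maps are well defined, and that (C1)--(C4) hold, is witnessed by
finitely many equations in finitely presented groups and in the finitely
presented ring $R$. True equations of this kind are recursively enumerable. So
the search finds a certificate if one exists, and one exists by
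Theorem~\ref{thm:certificate}.
\end{proof}

Theorem~\ref{thm:main} follows from Propositions~\ref{prop:machine}
and~\ref{prop:algorithm} and Lemma~\ref{lem:sound}.

\medskip
\noindent{\em Proof of Corollary~\ref{cor:main}.}\quad
Choose $I_+$ and $I_-$ recursively inseparable. The surface $Y_n$ is defined over
a number field. Its Weil restriction to $\Q$ is smooth and projective, and over
$\C$ it is the product of the conjugates of $Y_n$. These have isomorphic \'etale
fundamental groups. So the product is algebraically simply connected iff $Y_n$
is. By successive smooth hyperplane sections over $\Q$ we obtain a surface with
the same fundamental group as the product. All these steps are effective. An
algorithm as in~(i) would therefore separate $I_+$ from $I_-$.

Given a presentation of $\pi_1(Y)$ and a number $m$, one can decide whether there
is a nontrivial homomorphism to the symmetric group on $m$ letters. By quantifier
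elimination one can also decide whether there is one to $\GL_m(\C)$. Either of
the bounds in~(ii) would thus contradict~(i). \qed

\end{document}
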